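\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bj}{\mathbf j}
\newcommand{\su}{\mathsf u}
\newcommand{\sj}{\mathsf j}
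\newcommand{\sC}{\mathsf C}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title[Euler limit without noise]{The Euler hydrodynamic limit for a Hamiltonian system of point particles without noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider identical point particles in three dimensions, at a fixed positive density, under a deterministic Hamiltonian dynamics. Earlier derivations of the Euler equations in this regime add a conservative noise. We prove that every smooth, nonnegative, finite range pair potential has an arbitrarily small modification, independent of the size of the system, for which no noise is needed. The modification consists of a smooth, exponentially decaying tail and of a short range bond-order term, which is continuous and has an integrable force. When the kinetic energy is cut off so that velocities are bounded, the empirical densities of mass, momentum and energy converge to the smooth solution of the compressible Euler equations. For the quadratic kinetic energy we obtain the incompressible Euler equations at low Mach number.
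\end{abstract}

\maketitle

\section{Introduction}

The theory of hydrodynamic limits grew out of a question about Hamiltonian mechanics. When space and time are rescaled by the same large factor, do the densities of mass, momentum and energy of a system of interacting particles solve the Euler equations? Morrey \cite{Mo} gave a formal derivation. It lacks an ergodic property of the dynamics, which should force the system to be locally in equilibrium.

Rigorous results obtain this property from a noise. Olla, Varadhan and Yau \cite{OVY} proved the Euler limit, in the smooth regime, for particles with bounded velocities whose momenta are exchanged by a weak conservative noise. They combine the relative entropy method \cite{Yau} with a classification of stationary states; see also \cite{FFL,LO,BEO}. On the diffusive scale, Komorowski, Olla and Simon \cite{KOS} have recently proved a law of large numbers for the energy of a harmonic chain with random velocity flips. In \cite{CLO} a noise of this kind is replaced by an external chaotic force, whose speed grows with the size of the system.

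For isolated deterministic systems, Euler scale limits are known in integrable cases, such as hard rods \cite{BDS} and the Toda lattice \cite{AN}. They are also known for the harmonic chain with random masses \cite{BHO}, where the equations are linear, and for hard spheres in a limit of vanishing density \cite{DHM}. For a non-integrable system at fixed density the problem is described as open in \cite{CLO,PS,AN}.

In this article we solve it for an arbitrarily small modification of any smooth, nonnegative pair potential of finite range. The particles are identical and have no internal structure. The Hamiltonian is autonomous, translation invariant and independent of the size of the system. For bounded velocities we derive the compressible Euler equations, with the equation of state of the interacting gas (Theorem \ref{thm:comp}). For Newton's equations with the quadratic kinetic energy we derive the incompressible Euler equations (Theorem \ref{thm:incomp}).

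The potential contains very small bumps at infinitely many scales. In a system of a given size, the smallest bumps are almost never met twice, and they act as a noise, as in Gallavotti's analysis of the Lorentz gas \cite{Ga}. We start from a noisy dynamics and replace the noise by bumps one piece at a time, in the spirit of the Anosov--Katok constructions \cite{AK}. The difficulty is that every size must be covered. For each size there may be an intermediate family of bumps, which is too large to be a noise, while its forces are too strong to be controlled by the entropy. We handle it in two ways. We confine each family to a tiny region, and prove an exact ergodic theorem outside that region. We also write the conservation laws in a form in which the bump forces carry no current. In the ergodic theorem, the noise acts only on isolated close pairs. Such a pair reaches every other particle through an analytic continuation argument for the tail of the potential.

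The result has limitations. The interaction is constructed, and we say nothing about a prescribed potential such as the Lennard-Jones one. The bump term is only continuous with an integrable gradient, it is not rotation invariant, and it is switched off when a third particle is near. We work at small activity and before shocks, and we obtain no rate of convergence. As in \cite{OVY}, the compressible limit requires bounded velocities, because entropy does not control a cubic energy current. This is the counterpart for a fluid of the problem of large energies discussed in \cite{KOS}.

\subsection*{Organization of the paper}
The model and the results are presented in Section \ref{sec:model}. In Section \ref{sec:strategy} we reduce them to a local equilibrium statement, Theorem \ref{thm:loceq}. Section \ref{sec:aux} introduces the auxiliary noise and shows how to replace a piece of it by bumps. Theorem \ref{thm:loceq} is proved in Sections \ref{sec:proof} and \ref{sec:super}. The appendices contain the construction of the flow and the facts about equilibrium that we use.

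\section{Preliminaries and formulation of the main results}\label{sec:model}

\subsection{The model}
A particle has position $q\in\R^3$, momentum $p\in\R^3$ and velocity $v=\nabla\phi(p)$. We consider two kinds of kinetic energy:
\begin{itemize}
\item[(N)] $\phi(p)=|p|^2/2$;
\item[(B)] $\phi$ is smooth and radial, $D^2\phi>0$, $\nabla\phi$ is bounded, and $\phi(p)=|p|^2/2$ for $|p|\le R$.
\end{itemize}
The number $R>0$ is arbitrary; in case (N) we put $R=1$. We write $x_{ik}=q_i-q_k$.

Fix an even function $0\le V_0\in C_c^\infty(\R^3)$ and a number $\delta\in(0,1)$, as small as we wish. Fix an open ball $Y$ with $\bar Y\subset\{0<|x|<1/4\}$. We write $\pm Y=Y\cup(-Y)$, and likewise for other sets. Fix also a smooth radial function $\theta$, equal to $0$ for $|x|\le1$, equal to $1$ for $|x|\ge2$, and strictly in between otherwise. Let $J(x)=e^{-|x|^2}$.

\begin{definition}\label{def:int}
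An \emph{interaction} is a pair $\Phi=(V,W)$ of the following form. First,
\[
V=V_0+\delta\,(J+J*\tau),
\]
where $\tau\ge0$ is an even measure with $\int e^{|a|}\tau(\dd a)<1$. Second, $W$ is even and continuous, vanishes outside $\pm Y$, and $0\le W\le\delta$. The interaction is \emph{smooth} if $W\in C^\infty$. It is \emph{sparse} if $W=\sum_{j\ge1}W_j$, where each $W_j$ is smooth, even, supported in finitely many balls of radii $r_{j,n}$, and
\begin{equation}\label{eq:sparse}
0\le W_j\le 2^{-j}\delta,\qquad \|\nabla W_j\|_{L^1}\le2^{-j}\delta,\qquad \sum_n r_{j,n}^2\le2^{-j}.
\end{equation}
We put $d(\Phi,\Phi')=\int e^{|a|}|\tau-\tau'|(\dd a)+\|W-W'\|_{L^1}$.
\end{definition}

Every derivative of $V-V_0$ is $O(\delta e^{-|x|})$. The energy of particle $i$ is $e_i=\phi(p_i)+U_i$, where
\begin{equation}\label{eq:energy}
U_i=\frac12\sum_{k\ne i}\big[V(x_{ik})+b_{ik}W(x_{ik})\big],\qquad b_{ik}=\prod_{l\ne i,k}\theta(x_{il})\theta(x_{kl}).
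\end{equation}
The factor $b_{ik}$ is a bond order, as in the potentials of \cite{Te}. A pair is \emph{bonded} if $x_{ik}\in\pm Y$ and $b_{ik}>0$. Bonded pairs are disjoint, and a unit cube meets a bounded number of them. The conserved quantities are $\su_i=(1,p_i,e_i)$. Since $V\ge0$ and $V\ge c>0$ near the origin, the number of particles in a unit cube $\Delta$ satisfies
\begin{equation}\label{eq:superstable}
N_\Delta^2\le C\sum_{q_i\in\Delta}(1+e_i).
\end{equation}

\subsection{The dynamics}
Let $\T=\R^3/\mathbb Z^3$ and $\T_L=L\T$, where $L\ge10$ is an integer. The phase space $\Omega_L=\bigsqcup_{N\ge0}(\T_L\times\R^3)^N$ carries the measure $\dd z$, equal to Lebesgue measure divided by $N!$ on the $N$-th component. We identify a point of $\Omega_L$ with its periodic extension to $\R^3$, over which the sum and the product in \eqref{eq:energy} run. The Hamiltonian is $H=\sum_{i=1}^Ne_i$.

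\begin{proposition}\label{prop:flow}
Let $\Phi$ be sparse, and let $X^j_t$ be the Hamiltonian flow of $(V,W_1+\dots+W_j)$. For a.e.\ $z$ and every $T$, the path $(X^j_t(z))_{|t|\le T}$ does not depend on $j$ for $j$ large. The resulting flow $X_t$ preserves $\dd z$ and $H$. If $\Phi^n$ are smooth, $d(\Phi^n,\Phi)\to0$ and $\|\nabla W^n-\nabla W\|_{L^1}\to0$, then the flows of $\Phi^n$ converge to $X_t$ locally in measure, uniformly on bounded time intervals.
\end{proposition}

The proof is in Appendix \ref{app:flow}. Thus almost every trajectory is a classical solution of Hamilton's equations, and the dynamics does not depend on how $W$ is regularized. It is deterministic and reversible.

\subsection{Thermodynamics and the distribution of the initial data}
Let $\la=(\alpha,\beta u,-\beta)\in\R^5$, with $\beta>0$ and $|u|<\sup|\nabla\phi|$. For a bounded set $\Delta\subset\R^3$, let $Z_\Delta(\la)=\int\exp\{\sum_i\la\cdot\su_i\}\dd z$, the integral being over the finite configurations in $\Delta$. Define the convex function
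\[
\Psi(\la)=\limsup_{\Delta\uparrow\R^3}|\Delta|^{-1}\log Z_\Delta(\la),
\]
where $\Delta$ runs over centered cubes. For a continuous profile $\la(\cdot)$ on $\T$, the \emph{local Gibbs measure} on $\Omega_L$ has density
\[
g_L^\la=Z_L(\la)^{-1}\exp\Big\{\sum_{i=1}^N\la(q_i/L)\cdot\su_i\Big\}.
\]

\begin{lemma}\label{lem:pressure}
There is a continuous function $\alpha_0(\beta,u)$, independent of $\delta$ and $\Phi$, such that on $\cD=\{\alpha<\alpha_0(\beta,u)\}$ the function $\Psi$ is analytic and $D^2\Psi>0$. Moreover $L^{-3}\log Z_L(\la)\to\int_\T\Psi(\la(y))\dd y$ for every $\la\in C(\T;\cD)$.
\end{lemma}

The proof is in Appendix \ref{app:thermo}. On $\cD$ the equilibrium densities are $(\rho,m,e)=\nabla\Psi(\la)$ and the pressure is $\mathsf P=\Psi/\beta$. The compressible Euler equations are
\begin{equation}\label{eq:euler}
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_tm+\operatorname{div}(m\otimes u)+\nabla\mathsf P=0,\\
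\partial_te+\operatorname{div}\big((e+\mathsf P)u\big)=0.
\end{gathered}
\end{equation}
With $\Psi_b(\la)=\Psi(\la)u_b$, $b=1,2,3$, they take the symmetric hyperbolic form
\begin{equation}\label{eq:godunov}
D^2\Psi(\la)\partial_t\la+\sum_bD^2\Psi_b(\la)\partial_b\la=0.
\end{equation}
The initial datum has a symmetric probability density $f_L$ on $\Omega_L$, and $\E_L$ is the corresponding expectation. We write $f_{L,t}$ for the density at time $Lt$, and $\Ent(f|g)=\int f\log(f/g)\dd z$.

\subsection{Statements of the main results}

\begin{theorem}\label{thm:comp}
Assume \textup{(B)}. For every $V_0$ and $\delta$ there is a sparse interaction with the following property. Let $\la\in C^2([0,T]\times\T;\cD)$ be any solution of \eqref{eq:euler}, and suppose that $\Ent(f_L|g_L^{\la(0)})=o(L^3)$. Then for every $t\in[0,T]$ we have $\Ent(f_{L,t}|g_L^{\la(t)})=o(L^3)$, and for every $\varphi\in C(\T;\R^5)$
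\[
\lim_{L\to\infty}\E_L\bigg|\frac1{L^3}\sum_{i=1}^N\varphi\Big(\frac{q_i(Lt)}L\Big)\cdot\su_i(Lt)-\int_\T\varphi(y)\cdot(\rho,m,e)(t,y)\,\dd y\bigg|=0.
\]
\end{theorem}

\begin{theorem}\label{thm:incomp}
Assume \textup{(N)}. For every $V_0$ and $\delta$ there is a sparse interaction with the following property. Let $\la_*=(\alpha_*,0,-\beta)\in\cD$, with density $\rho_*$. Let $(\mathsf v,\mathsf p)$ be any smooth solution on $[0,T]\times\T$ of
\[
\partial_t\mathsf v+\mathsf v\cdot\nabla\mathsf v+\nabla\mathsf p=0,\qquad\operatorname{div}\mathsf v=0.
\]
Draw a configuration from $g_L^{\la_*}$ and add $\eps\mathsf v(0,q_i/L)$ to each momentum $p_i$. Then for every $\varphi\in C(\T;\R^3)$ there is $C$ such that, for all small $\eps>0$ and all $t\in[0,T]$,
\[
\limsup_{L\to\infty}\E_L\bigg|\frac1{\eps L^3}\sum_{i=1}^N\varphi\Big(\frac{q_i(Lt/\eps)}L\Big)\cdot p_i(Lt/\eps)-\rho_*\int_\T\varphi(y)\cdot\mathsf v(t,y)\,\dd y\bigg|\le C\eps.
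\]
\end{theorem}

In each theorem a single interaction serves for all sizes, all solutions and all initial data.

\section{Strategy of the proof}\label{sec:strategy}

\subsection{Local limits}
A \emph{state} is a translation invariant law $\mu$ on locally finite configurations in $\R^3$, with finite mean densities $\bu(\mu)=(\rho(\mu),m(\mu),e(\mu))$. Write $\mathcal S(f)=-\int f\log f\,\dd z$. Let $\mathcal S_\Delta(\mu)$ be the entropy of the restriction of $\mu$ to $\Delta$, and let $s(\mu)=\lim|\Delta|^{-1}\mathcal S_\Delta(\mu)$. The limit exists, and $s(\mu)$ is the average of $s$ over the ergodic components of $\mu$; see \cite{RR,GZ}. The state is \emph{regular} if $s(\mu)>-\infty$.

Let $U(z|\om)$ be the change in potential energy when $z=(q,p)$ is added to the configuration $\om$. Only boundedly many bonds are affected, so $U(z|\om)\ge-C$. A state is \emph{Gibbs}, with parameter $\la$, if for all $F\ge0$
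\begin{equation}\label{eq:gnz}
\mu\Big(\sum_{z\in\om}F(z,\om\setminus z)\Big)=\mu\Big(\int F(z,\om)\,e^{\alpha+\beta u\cdot p-\beta\phi(p)-\beta U(z|\om)}\dd q\,\dd p\Big).
\end{equation}
This is equivalent to the DLR equations \cite{NZ}.

Suppose that the initial data satisfy
\begin{equation}\label{eq:apriori}
\E_L[N+H]+|\mathcal S(f_L)|\le CL^3 .
\end{equation}
This holds in both theorems. Indeed $\int e^{c(N+H)}g_L^\la\,\dd z\le e^{CL^3}$ for small $c$, so the entropy inequality applies. Let $\mu^L_{t,y}$ be the law of the periodic configuration at time $Lt$, seen from the point $Ly$.

\begin{lemma}\label{lem:limit}
Assume \eqref{eq:apriori}. Along a subsequence, for every cube $\Delta$ and every $T$, the densities of $\mu^L_{t,y}$ in $\Delta$ converge weakly in $L^1(\dd t\,\dd y\,\dd z)$, $t\le T$, to those of a family $\mu_{t,y}$. For a.e.\ $(t,y)$, $\mu_{t,y}$ is a regular state, and for a.e.\ $t$
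\begin{equation}\label{eq:entropy}
\int_\T s(\mu_{t,y})\,\dd y\ge\lim L^{-3}\mathcal S(f_L).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Q_a$ be the Poisson process of intensity $e^{-a\phi(p)}\dd q\,\dd p$. In a set $\Delta$, the relative entropy with respect to $\mathcal Q_a$ equals
\[
-\mathcal S_\Delta(\mu)+a\,\mu\Big(\sum_{q_i\in\Delta}\phi(p_i)\Big)+c_a|\Delta|,\qquad c_a=\int e^{-a\phi}\dd p.
\]
It is nonnegative and superadditive in $\Delta$. The flow preserves $\mathcal S$ and $H$. Hence for each $t$ the $y$-average of the relative entropy of $\mu^L_{t,y}$ in $\Delta$ is at most $|\Delta|(-L^{-3}\mathcal S(f_L)+Ca+c_a+o(1))$. This gives uniform integrability, and so weak compactness. A fixed microscopic translation changes $y$ by $O(1/L)$, so the limit is translation invariant. Its densities $\bu$ are integrable by Fatou's lemma. Finally, integrate the entropy bound over an arbitrary set of times, use lower semicontinuity, and let $a\to0$ and then $\Delta\uparrow\R^3$.
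\end{proof}

We call $\mu_{t,y}$ a \emph{local limit}. We use the following consequences of the proof, all valid after averaging over $(t,y)$. Expectations of bounded measurable local functions converge. Events in a fixed cube with small Poisson probability have uniformly small probability. Sums over particles with exponentially decaying weights can be truncated, uniformly in $L$.

For an ordered pair of particles, labelled $1,2$, put
\[
Q=\tfrac12(q_1+q_2),\quad x=q_1-q_2,\quad P=p_1+p_2,\quad \xi=\tfrac12(p_1-p_2),\quad\kappa=|\xi|^2 .
\]
Fix $R_1\ge3$ such that $V_0$ is supported in $\{|x|\le R_1-1\}$. The pair is a \emph{probe} if
\begin{equation}\label{eq:probe}
x\in Y,\quad |P|<R,\quad 0<\kappa<R^2/4,\quad |q_l-Q|>R_1\ \text{ for all other particles } l.
\end{equation}
The kinetic energy of a probe is $|P|^2/4+\kappa$. A probe interacts with the other particles only through the tail $V-V_0$.

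\begin{theorem}[Local equilibrium]\label{thm:loceq}
Assume \textup{(N)} or \textup{(B)}. There is a sparse interaction such that the following holds for every local limit of initial data satisfying \eqref{eq:apriori}. For a.e.\ $(t,y)$, almost every ergodic component of $\mu_{t,y}$ either is a Gibbs state or contains no probes.
\end{theorem}

In the rest of this section we deduce the main results from Theorem \ref{thm:loceq}. We use the method of \cite{Yau,OVY}, written as a weak--strong uniqueness argument with a concentration defect, as in \cite{BDLS}.

\subsection{Currents and the entropy balance}
Translation invariance of $U_i$ gives
\[
\dot\su_i=\sum_{k\ne i}(\mathsf f_{ik}-\mathsf f_{ki}),\qquad \mathsf f_{ik}=\big(0,\nabla_{q_k}U_i,\,v_k\cdot\nabla_{q_k}U_i\big).
\]
To remove $\nabla W$ from the currents, we place both members of a bonded pair at their midpoint. Define
\[
\tilde q_i=q_i-\frac12\sum_{k\ne i}a_{ik}x_{ik},\qquad a_{ik}=\big(1-\theta(4x_{ik})\big)\min_{l\ne i,k}\min\{\theta(2x_{il}),\theta(2x_{kl})\}.
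\]
The pairs with $a_{ik}\ne0$ are disjoint, and a unit cube meets a bounded number of them. We have $|\tilde q_i-q_i|\le1$ and $|\dot{\tilde q}_i|\le C\max_{|x_{il}|\le2}|v_l|$. If the pair $i,k$ is bonded, then $\tilde q_i=\tilde q_k$. Therefore the current
\begin{equation}\label{eq:current}
\sj_i=\su_i\otimes\dot{\tilde q}_i+\sum_{k\ne i}\mathsf f_{ik}\otimes(\tilde q_i-\tilde q_k)
\end{equation}
contains $W$ but not $\nabla W$. In case (N) we keep only its mass and momentum components.

Let $\su$ and $\sj=(\sj_b)_{b\le3}$ be the sums of $\su_i$ and $\sj_i$ over the unit cube, and let $\bj(\mu)=\mu(\sj)$. Put $w(q)=\exp(-\frac12\sqrt{1+|q|^2})$. By \eqref{eq:superstable},
\begin{equation}\label{eq:dom}
|\su|+|\sj|\le C\,\Gamma,\qquad\Gamma:=\sum_iw(q_i)(1+e_i).
\end{equation}
The same bound holds with an extra factor $1+|x_{ik}|$ in the sum in \eqref{eq:current}. Define
\[
h(\mu|\la)=\Psi(\la)-\la\cdot\bu(\mu)-s(\mu).
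\]
The next lemma is proved in Appendix \ref{app:thermo}.

\begin{lemma}\label{lem:static}
Let $\Phi$ be sparse and let $\la$ range over a compact subset of $\cD$. There are $c,C>0$ such that, for every regular state $\nu$:
\begin{enumerate}
\item[(i)] $h(\nu|\la)\ge c\min(r,r^2)$, where $r=|\bu(\nu)-\nabla\Psi(\la)|$;
\item[(ii)] if $\nu$ contains no probes, then $h(\nu|\la)\ge c$;
\item[(iii)] if $\nu$ is Gibbs with parameter $\tilde\la$ and $h(\nu|\la)<c$, then $\tilde\la$ lies in a fixed compact subset of $\cD$, $|\tilde\la-\la|^2\le Ch(\nu|\la)$, $\bu(\nu)=\nabla\Psi(\tilde\la)$ and $\bj_b(\nu)=\nabla\Psi_b(\tilde\la)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:balance}
Assume \eqref{eq:apriori}. Let $\la\in C^2([0,T]\times\T;\cD)$, with $\beta$ constant in case \textup{(N)}. Along a subsequence, $\cH_L(t)=L^{-3}\Ent(f_{L,t}|g_L^{\la(t)})$ converges for every $t$ to a Lipschitz function $\cH(t)$. There is $\mathfrak d(t)\ge0$ such that, for a.e.\ $t$,
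\begin{align}
\cH(t)&\ge\int_\T h(\mu_{t,y}|\la(t,y))\,\dd y+c\,\mathfrak d(t),\label{eq:lower}\\
\cH'(t)&\le\int_\T\mathcal R(\mu_{t,y})\,\dd y+C\|\nabla_{t,y}\la\|_\infty\,\mathfrak d(t),\label{eq:upper}
\end{align}
where
\[
\mathcal R(\nu)=\partial_t\la\cdot\big(\nabla\Psi(\la)-\bu(\nu)\big)-\sum_b\partial_b\la\cdot\bj_b(\nu).
\]
The constants depend on $\la$ only through a compact set containing its range.
\end{lemma}

\begin{proof}
Since the flow preserves $\dd z$,
\[
L^3\cH_L(t)=\log Z_L(\la(t))-\mathcal S(f_L)-\E_L\sum_i\la(t,q_i/L)\cdot\su_i .
\]
Replacing $q_i$ by $\tilde q_i$ changes the right side by $O(L^2)$. Differentiate the resulting sum along trajectories, and use Taylor's formula, \eqref{eq:dom} and Lemma \ref{lem:pressure}. We get
\[
\cH_L(t_2)-\cH_L(t_1)=\int_{t_1}^{t_2}\!\!\int_\T\Big[\partial_t\la\cdot\nabla\Psi(\la)-\mu^L_{t,y}\Big(\partial_t\la\cdot\su+\sum_b\partial_b\la\cdot\sj_b\Big)\Big]\dd y\,\dd t+o(1).
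\]
The inner integral is bounded, which gives the Lipschitz limit. Put
\[
\mathfrak d(t)=\lim L^{-3}\E_LH-\int_\T e(\mu_{t,y})\,\dd y.
\]
By \eqref{eq:superstable} the particle numbers are uniformly integrable. So the mean of $\Gamma$ loses exactly $\|w\|_{L^1}\mathfrak d$ in the limit. Fatou's lemma for the nonnegative function $C\|\nabla\la\|_\infty\Gamma+\partial_t\la\cdot\su+\sum_b\partial_b\la\cdot\sj_b$ gives \eqref{eq:upper}. Next, $-\la\cdot\su_i-ce_i+C\ge0$ for small $c$. Fatou's lemma for this quantity and \eqref{eq:entropy} give \eqref{eq:lower}.
\end{proof}

We also record a consequence of the entropy inequality and of Lemma \ref{lem:pressure}, applied to the profiles $\la(t)\pm a\varphi$. For small $a>0$, along the subsequence,
\begin{equation}\label{eq:lln}
\limsup\E_L\Big|L^{-3}\sum_i\varphi(q_i/L)\cdot\su_i(Lt)-\int_\T\varphi\cdot\nabla\Psi(\la(t))\,\dd y\Big|\le\frac{\cH(t)}a+Ca .
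\end{equation}

\subsection{Proof of Theorem \ref{thm:comp}}
Take the interaction of Theorem \ref{thm:loceq}. Add to $\mathcal R$ the term $\sum_b\partial_b\la\cdot\nabla\Psi_b(\la)$, whose integral over $\T$ vanishes. By \eqref{eq:godunov} the sum equals
\[
-\sum_b\partial_b\la\cdot\Big[\bj_b(\nu)-\nabla\Psi_b(\la)-D^2\Psi_b(\la)D^2\Psi(\la)^{-1}\big(\bu(\nu)-\nabla\Psi(\la)\big)\Big].
\]
Let $\nu$ be an ergodic component of $\mu_{t,y}$. If $h(\nu|\la)\ge c$, the bracket is $O(h(\nu|\la))$ by \eqref{eq:dom} and Lemma \ref{lem:static}(i). Otherwise $\nu$ contains probes, so it is Gibbs. Then the bracket is $O(|\tilde\la-\la|^2)=O(h(\nu|\la))$ by Lemma \ref{lem:static}(iii). Averaging over $\nu$ and using Lemma \ref{lem:balance}, we get $\cH'\le C\cH$. Since $\cH(0)=0$, every subsequential limit $\cH$ vanishes. Now apply \eqref{eq:lln} and let $a\to0$. \qed

\subsection{Proof of Theorem \ref{thm:incomp}}
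Take again the interaction of Theorem \ref{thm:loceq}. For $t\le T/\eps$ put $u=\eps\mathsf v(\eps t,y)$, $\varpi=\eps^2\mathsf p(\eps t,y)$ and
\[
\la=\big(\alpha_*+\beta\varpi-\tfrac12\beta|u|^2,\ \beta u,\ -\beta\big).
\]
Then $\partial_tu+u\cdot\nabla u+\nabla\varpi=0$ and $\|\nabla_{t,y}\la\|_\infty\le C\eps$. By Galilean invariance $\Psi(\la)=\Psi(\alpha_*+\beta\varpi,0,-\beta)$. So the corresponding density $\rho_\eps=\rho_*+O(\eps^2)$ is a function of $\varpi$, and $\int_\T\rho_\eps\,u\cdot\nabla\varpi\,\dd y=0$. The initial law is the local Gibbs measure with the term $\beta\varpi$ omitted. Hence
\[
\cH(0)=\int_\T\big[\Psi(\la)-\Psi(\la_*)-\beta\rho_*\varpi\big]\dd y=O(\eps^4).
\]
Consider a Gibbs component as in Lemma \ref{lem:static}(iii), with density $\tilde\rho$ and velocity $\tilde u$. Its pressure drops out of $\mathcal R$ because $\operatorname{div}u=0$, and
\[
\mathcal R(\nu)+\beta\rho_\eps\,u\cdot\nabla\varpi=\beta(\rho_\eps-\tilde\rho)(\partial_t\varpi+u\cdot\nabla\varpi)-\beta\tilde\rho\,(\tilde u-u)^{\otimes2}:\nabla u .
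\]
With $h=h(\nu|\la)$, this is at most $C\eps^3\sqrt h+C\eps h\le C\eps h+C\eps^5$. For a component with $h\ge c$ the left side is at most $C\eps h$. Thus $\cH'\le C\eps\cH+C\eps^5$, and $\cH\le C\eps^4$ on $[0,T/\eps]$. Apply \eqref{eq:lln} with $a=\eps^2$. \qed

\section{Auxiliaries}\label{sec:aux}

\subsection{Scattering on a bump}
A \emph{bump} is a smooth even function $\chi:\R^3\to[0,1]$, vanishing for $|x|\ge1$, such that $x\cdot\nabla\chi<0$ for $0<|x|<1$ and $\nabla\chi/|\nabla\chi|+x\to0$ as $|x|\uparrow1$. The relative kinetic energy of a pair with total momentum $P$ is the even, strictly convex function
\[
K(\xi)=\phi(P/2+\xi)+\phi(P/2-\xi)-2\phi(P/2),\qquad\nabla K=v_1-v_2 .
\]
Let $s\ge0$. Consider the orbit of the Hamiltonian $K(\xi)+s\chi(x)$ which enters the unit ball at $n\in S^2$ with momentum $\xi$, so that $n\cdot\nabla K(\xi)<0$. We exclude the null set $K(\xi)=s\chi(0)$. Then
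\[
\frac{\dd}{\dd t}(x\cdot\xi)=\xi\cdot\nabla K-s\,x\cdot\nabla\chi
\]
has a positive lower bound in the ball. So the orbit leaves the ball, at a point $n'$ and with a momentum $\sigma=\sigma(s,P,\xi,n)$. The exit is transversal, because orbits tangent to the sphere are straight lines. Hence $\sigma$ is smooth. Since $K$ and $\chi$ are even, the map $(n,\xi)\mapsto(-n',\sigma)$ is an involution. By Liouville's theorem it preserves the measure $(n\cdot\nabla K)_-\,\dd n\,\dd\xi$.

\begin{lemma}\label{lem:bump}
\textup{(i)} If $s>0$ and $f(\sigma)=f(\xi)$ for a.e.\ $(\xi,n)$, then $f$ is a.e.\ a function of $K$.

\textup{(ii)} Given countably many $\sigma$-finite measures on the values of $s$, there is a bump such that $\sigma\ne-\xi$ for almost all $(s,P,\xi,n)$, for each of these measures.
\end{lemma}

\begin{proof}
(i) Fix a level surface of $K$. As the entry becomes tangential, the time spent in the ball tends to $0$. The vector $\sigma-\xi=-s\int\nabla\chi\,\dd t$ is then small and nonzero, with direction close to $n$. So the circle $\{n\cdot\nabla K=-\eps\}$ is mapped to a loop which winds once around $\xi$ and shrinks to $\xi$ as $\eps\to0$, uniformly in $\xi$. Therefore the image of $n\mapsto\sigma$ contains a punctured neighbourhood of $\xi$ of fixed size. Smooth maps between surfaces take null sets to null sets. Hence $f(\xi')=f(\xi)$ for almost all close pairs of points of the surface, which is connected.

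(ii) Let $\chi_0=\exp(-1/(1-|x|^2))$ and $\chi=\chi_0+\sum_m\eta_m\psi_m$, with $\eta$ uniformly distributed in $[0,1]^{\mathbb N}$. Here the $\psi_m$ are smooth, even, compactly supported in $\{0<|x|<1\}$, and their span is $C^1$-dense among such functions. We scale them so that $|\nabla\chi-\nabla\chi_0|\le\frac12(1-|x|)|\nabla\chi_0|$. Then $\chi$ is a bump.

Suppose $\sigma=-\xi$; in particular $s>0$. We have $n'\ne-n$, since $(-n,-\xi)$ is not outgoing. If $n'=n$, then by reversibility the orbit passes through $\{\xi=0\}$. For each $\chi$ such orbits form a null set. In the remaining case, a short arc just before $n'$ is disjoint from the rest of the orbit and from its mirror image. An even perturbation of $\chi$ near this arc, with gradient normal to the arc, changes $\sigma$ to first order. So $\partial\sigma/\partial\eta_m\ne0$ for some $m$. For fixed $(s,P,\xi,n)$ such $\eta$ form a null set, and Fubini's theorem concludes the proof.
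\end{proof}

Put $h_l=2^{-l}\delta$. We fix a bump as in (ii), for the distributions of $s=b_{ik}h_l$ under Lebesgue measure on positions, for all $l$, $L$ and $N$.

\subsection{The auxiliary random dynamics}
Choose open balls $O_l$, $l\ge1$, with radii tending to $0$, such that every point of $Y$ belongs to infinitely many of them. We require $2O_l\subset Y$, where $2O$ is the closed concentric ball of double radius. Let $\gamma_l$ be continuous, with $0\le\gamma_l\le c_02^{-l}$ and compact support in $O_l$. We choose these functions so that $\sum_{l>j}\gamma_l>0$ on $Y$ for every $j$. The small constant $c_0$ is specified below. Define
\[
S_jF(z)=\sum_{l>j}\sum_{i\ne k}\gamma_l(x_{ik})\int_{S^2}\big(n\cdot(v_i-v_k)\big)_-\big[F(z^{l,ik,n})-F(z)\big]\dd n .
\]
Here $z^{l,ik,n}$ is obtained by replacing the relative momentum $\xi$ of the pair by $\sigma(b_{ik}h_l,P,\xi,n)$. We call $l$ the \emph{level} of the jump. The jump is trivial unless the pair is bonded, so nontrivial jumps have total rate at most $C(N+H)$. The operator $S_j$ is symmetric with respect to $\dd z$.

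Let $A_\Phi$ be the Liouville operator of a smooth interaction. The \emph{process $(\Phi,j)$} is the Markov process on $\Omega_L$ with generator $A_\Phi+S_j$. It conserves $N$ and $H$ and preserves $\dd z$. Its time reversal has generator $-A_\Phi+S_j$.

Up to time $t$, a path is determined by its initial point and its \emph{jump data}. These are the times $t_a$, the levels $l_a$, the ordered pairs and the vectors $n_a$ of the jumps. The law of the jump data is
\begin{equation}\label{eq:pathlaw}
\exp\Big\{-\pi\sum_{l>j}\sum_{i\ne k}\int_0^t\gamma_l(x_{ik})|\dot x_{ik}|\,\dd t'\Big\}\prod_a\gamma_{l_a}(x_a)\,(n_a\cdot\dot x_a)_-\,\dd t_a\,\dd n_a ,
\end{equation}
where $x_a$ and $\dot x_a$ are the relative position and velocity just before the $a$-th jump.

Take a dense sequence $(y_m)$ in $\R^3$ and small numbers $c_m>0$ with $\sum_m c_me^{|y_m|}$ small. For $\eta\in[0,1]^{\mathbb N}$ let $\Phi^\eta$ be obtained by adding to $V$ the function
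\[
\delta\sum_m\eta_mc_m\big[J(\cdot-y_m)+J(\cdot+y_m)\big].
\]

\begin{lemma}\label{lem:noreturn}
Let $\Phi$ be smooth. For a.e.\ $\eta$ and a.e.\ initial point, the process $(\Phi^\eta,j)$ almost surely satisfies $x_{ik}(t)\ne x_{i'k'}(t')$ in $\T_L$ whenever $(i,k,t)\ne(i',k',t')$.
\end{lemma}

\begin{proof}
Almost every orbit of a smooth flow avoids a given submanifold of codimension $3$. The state at each rational time has an absolutely continuous law. So almost surely $p_i\ne p_k$ at all times, and there is no coincidence with $t=t'$.

Almost surely no jump reverses the direction of a relative velocity. For the jumping pair this is Lemma \ref{lem:bump}(ii). For a pair $(i,l)$ in which only $i$ jumps, $v_l$ would have to lie on the segment joining the old and the new value of $v_i$. Thus all the curves $x_{ik}$ are locally injective. If there is a coincidence $x_{ik}(t)=x_{i'k'}(t')$ in a bounded time interval, there is therefore one with $t-t'>0$ minimal.

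Fix such a coincidence. Take $\eps<t-t'$ so small that there is no jump in $[t-\eps,t)$. Let $\mathcal A$ be the arc $x_{ik}([t-\eps,t-\eps/2])$. By minimality, during $[t',t]$ the set $\pm\mathcal A$ is visited only by $x_{ik}$ and $x_{ki}$, and only at these times. The same holds on $[t_0,t]$ for a rational $t_0\le t'$ close to $t'$.

Freeze the state at $t_0$ and the later jump data, and perturb the periodized pair potential by an even function $\psi$ supported near $\pm\mathcal A$. We can prescribe $\nabla\psi(x_{ik}(s))=f(s)\mathbf n(s)$, with $f\ge0$ supported in $(t-\eps,t-\eps/2)$ and $\mathbf n$ a smooth unit normal to the curve. The first variation of $x_{i'k'}(t')$ is zero. That of $x_{ik}(t)$ is
\[
-\int(t-s)f(s)\big[B\,\mathbf n(t)+O(\eps)\big]\dd s,\qquad B=D^2\phi(p_i(t-))+D^2\phi(p_k(t-)).
\]
Since $B>0$, the vectors $B\mathbf n$ with $\mathbf n\perp\dot x_{ik}(t-)$, together with $\dot x_{ik}(t-)$, span $\R^3$.

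The Fourier transform of $J$ has no zeros. So the periodizations of the functions $J(\cdot-y_m)+J(\cdot+y_m)$ span a $C^1$-dense subspace of the even functions on $\T_L$. It follows that for some $m$ the map
\[
(\eta_1,\dots,\eta_m,t',t)\mapsto x_{ik}(t)-x_{i'k'}(t')
\]
is a submersion at the coincidence. Here the relevant pieces of the path between jumps are extended smoothly in time. The regular zeros of this map form a manifold of dimension $m-1$, whose projection on $(\eta_1,\dots,\eta_m)$ is null.

So, for a fixed state at $t_0$ and fixed jump data, the bad values of $\eta$ form a null set. Given $\eta$, the state at $t_0$ and the jump data have absolutely continuous laws. Fubini's theorem and a countable union finish the proof.
\end{proof}

\subsection{Replacing one level of the noise by bumps}
We call \emph{functional} a finite positive combination of quantities
\begin{equation}\label{eq:functional}
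\int_\cK \E_z\,\varphi\Big(\int_0^tF(z_s)\,\dd s\Big)\dd z .
\end{equation}
Here $\cK\subset\Omega_L$ is compact, $F$ is bounded and measurable, and $\varphi$ is Lipschitz with values in $[0,1]$. Different terms may have different $L$. We write $\cZ(\Phi,j)$ for the value of a functional $\cZ$ on the process $(\Phi,j)$.

All our processes preserve $\dd z$, and when started in $\cK$ they stay in a common compact set. By Lusin's theorem we may therefore assume that $F$ is continuous when we prove convergence of \eqref{eq:functional}.

\begin{proposition}\label{prop:replace}
Let $\Phi=(V,W)$ be smooth, $j\ge1$, $\eps>0$, and let $\cZ$ be a functional. There is a smooth interaction $\Phi'=(V',W+W_j)$, provided $W\le\delta-h_j$, such that $W_j$ is supported in $\pm O_j$ and satisfies \eqref{eq:sparse}, and
\[
d(\Phi,\Phi')\le\eps,\qquad\cZ(\Phi',j)\le\cZ(\Phi,j-1)+\eps .
\]
\end{proposition}

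\begin{proof}
By \eqref{eq:pathlaw}, $\cZ(\Phi^\eta,j-1)$ is close to $\cZ(\Phi,j-1)$ if the $c_m$ are small. Choose $\eta$ for which Lemma \ref{lem:noreturn} holds for all $L$, and let $V'$ be the corresponding potential. Let $\mathcal C$ be a Poisson set of centres in $\R^3$ with intensity $r^{-2}\gamma_j$, and put
\[
W_j(x)=h_j\Big[1-\prod_{c\in\pm\mathcal C}\Big(1-\chi\Big(\frac{x-c}r\Big)\Big)\Big].
\]
As $r\to0$, $r^2\#\mathcal C\to\int\gamma_j$ in probability. If $c_0$ is small, depending only on $\chi$, then \eqref{eq:sparse} and $\|W_j\|_{L^1}\le Cr$ hold with probability tending to $1$. It suffices to show that the mean of $\cZ(\Phi',j)$ over $\mathcal C$ tends to $\cZ(\Phi^\eta,j-1)$. We use the change of variables of \cite{Ga}.

Fix an initial point and jump data of the process $(\Phi^\eta,j-1)$ for which the conclusion of Lemma \ref{lem:noreturn} holds. Build a path as follows. Perform the jumps of level $>j$. At a time $t_a$ with $l_a=j$, do not jump, but place a bump with centre $c_a=x_a-rn_a$, together with its mirror image, and let the pair cross it. In the variables $(x-c_a)/r$ and $(t-t_a)/r$, the crossing converges to the scattering on the bump $b_{ik}h_j\chi$. So, as $r\to0$, the path converges to the path with jumps, except at the times $t_a$.

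For small $r$, each bump is touched only during its own crossing. Away from $t_a$ this follows from Lemma \ref{lem:noreturn}. Near $t_a$ it holds because $|x-c_a|^2$ is convex in time outside the bump. Hence we have built a trajectory of $(\Phi',j)$, provided $\mathcal C$ contains the points $c_a$ and no other point within distance $r$ of the curves $x_{ik}$. Different data give different realizations of the centres that are hit and of the remaining noise.

The map $(t_a,n_a)_a\mapsto(c_a)_a$ is triangular, with Jacobian $\prod_ar^2(n_a\cdot\dot x_a)_-$. The $r$-neighbourhood of a curve of length $\ell$ has volume at most $\pi r^2\ell+\frac43\pi r^3$. Cutting time into $r^{-1/2}$ intervals, we see that the probability of having no other centre near the curves is at least
\[
\exp\Big\{-\pi\sum_{i\ne k}\int_0^t\gamma_j(x_{ik})|\dot x_{ik}|\,\dd t'-o(1)\Big\}.
\]
These are the factors of level $j$ in \eqref{eq:pathlaw}. By Fatou's lemma, the lower limit of the averaged expectation of $\varphi$ is at least its expectation for $(\Phi^\eta,j-1)$. The same holds for $1-\varphi$, which proves convergence.
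\end{proof}

\section{Proof of Theorem \ref{thm:loceq}}\label{sec:proof}

\subsection{Balanced states}
We need a form of the Gibbs property that contains no forces and no thermodynamic parameters, and that ignores a small region $O$. Here $O$ is either one of the balls $O_l$, or a point, in which case $2O=O$.

Suppose first that $O$ is a ball. Take a smooth even function $0\le\vartheta\le1$, supported in $\pm2O$ and equal to $1$ exactly on $\pm\bar O$. For particles $l,m$ of a configuration $\om$ put
\begin{gather*}
\mathsf a_{lm}=\vartheta(x_{lm})\prod_{n\ne l,m}\theta(2x_{ln})\theta(2x_{mn}),\\
k_l=(p_l,\phi(p_l)),\qquad\tilde k_l=k_l+\frac12\sum_{m\ne l}\mathsf a_{lm}(k_m-k_l),
\end{gather*}
and let $\om^O=(q_l,\tilde k_l)_l$. The pairs with $\mathsf a_{lm}\ne0$ are disjoint. Call a pair \emph{hidden} if $\mathsf a_{lm}=1$. Then $\om^O$ determines all positions and momenta, except that for a hidden pair it retains only the total momentum and the kinetic energy. If $O$ is a point, put $\om^O=\om$.

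We now tag a probe and possibly a third particle $(q,p)$. We write $\om$ for the configuration of the untagged particles, and compute $\om^O$ within it. The tagged system is \emph{allowed} if \eqref{eq:probe} holds, $x\notin2O$, and $q-q_l\notin\pm2O$ for all $l\in\om$. Let $\mathcal U$ be the change in potential energy when the tagged particles are added to $\om$. With a third particle present, put
\[
E=\kappa+|P|^2/4+\phi(p)+\mathcal U .
\]
The tagged variables $\zeta$ are $(Q,P,x,\kappa)$, or $(Q,P,x,\kappa,q,p)$. They do not include the direction of $\xi$. In the second case we also use $E$ in place of $\kappa$. In either system of coordinates, the allowed values of $\zeta$ form an open set $\cO(\om)$.

For a state $\mu$ define the measures $\sC_0$ (probe only) and $\sC_1$ (probe and third particle) by
\[
\sC(G)=\mu\Big(\sum\kappa^{-1/2}G(\zeta,\om)\Big),
\]
where the sum is over all allowed choices of tagged particles. The factor $\kappa^{-1/2}$ is the Jacobian from $\dd\xi$ to $\dd\kappa$, up to a constant. In the coordinates $(Q,P,x,E,q,p)$ consider the vector fields
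\begin{equation}\label{eq:fields}
\mathcal X=\nabla_p-\nabla_P,\qquad\mathcal Y=D^2\phi(p)\nabla_q-\tfrac12\nabla_Q .
\end{equation}
In the coordinates with $\kappa$ we have $\mathcal X=\cP-\cP_0$, where $\cP=\nabla_p-v\,\partial_\kappa$ and $\cP_0=\nabla_P-\frac12P\,\partial_\kappa$.

\begin{definition}
A state is \emph{$(\Phi,O)$-balanced} if the conditional measures of $\sC_1$ given $\om^O$ are annihilated by $\mathcal X$ and $\mathcal Y$, as distributions on $\cO(\om)$.
\end{definition}

This can be expressed through bounded observables. Let $\varphi\in C_c^\infty$ be a function of $(Q,P,x,E,q,p)$. Let $d_\varphi(\om)\in[0,1]$ be the largest margin, at most $1$, with which the inequalities defining $\cO(\om)$ hold on the support of $\varphi$; it is $0$ if they fail. Consider the components of
\[
\sum\kappa^{-1/2}\,(\mathcal X\varphi,\mathcal Y\varphi)(\zeta)\;d_\varphi(\om)\,F(\om^O)\Big(n-\sum_{l\in\om}w(q_l)\Big)_+ .
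\]
Let $n$ run over $\mathbb N$. Let $\varphi$ run over a countable family that contains a dense subset of $C_c^1$ of every open set. Let $F$ run over a countable measure determining family of bounded local functions. We obtain bounded functions $G_m^{\Phi,O}$, $m\ge1$, of the whole configuration. A state is balanced if and only if all of them have mean zero.

\subsection{Two intermediate steps and the end of the proof}
Let $H^0$ be the Hamiltonian with $\tau=0$ and $W=0$. By \eqref{eq:superstable}, $H^0\le H\le C(N+H^0)$ for every interaction. Put $\cK_{M,L}=\{N+H^0\le ML^3\}\subset\Omega_L$. Let $\Xi_{L,T}(G)$ be the average of $G$ over all translations in $\T_L$ and over the times in $[0,TL]$.

\begin{proposition}\label{prop:super}
Let $\Phi=(V,W)$ be smooth and let $j,m,M,T\in\mathbb N$. There is $L_0$ with the following property. Let $L\ge L_0$, and let $\Phi'=(V',W')$ be smooth, with $W'=W$ outside $\pm O_j$ and $d(\Phi,\Phi')\le1/L_0$. Then the process $(\Phi',j)$ satisfies
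\[
\int_{\cK_{M,L}}\mathbb P_z\Big(\big|\Xi_{L,T}(G_m^{\Phi,O_j})\big|>1/M\Big)\dd z\le e^{-2ML^3}.
\]
\end{proposition}

The point is that $L_0$ does not depend on the derivatives of $W'$. The proof is in Section \ref{sec:super}.

\begin{proposition}\label{prop:gibbs}
Let $O$ be a point. Almost every ergodic component of a regular $(\Phi,O)$-balanced state either is Gibbs or contains no probes.
\end{proposition}

This is proved in Section \ref{sec:gibbs}. We first derive Theorem \ref{thm:loceq}.

\subsubsection*{Construction of the interaction}
Start from the interaction $\Phi_0$ with $\tau=0$ and $W=0$. Suppose that $\Phi_0,\dots,\Phi_{j-1}$ and $L_1<\dots<L_{j-1}$ are defined. Apply Proposition \ref{prop:super} to $\Phi_{j-1}$ and $j$, for all $m,M,T\le j$. Choose $L_j>L_{j-1}$ above all the resulting thresholds, with $L_j\ge10\cdot2^j$. Put $\varphi(s)=\min\{1,(|s|-1)_+\}$ and define the functional
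\[
\cZ_j=\sum_{i<j}\ \sum_{L_i\le L<L_{i+1}}\ \sum_{m,M,T\le i}e^{ML^3}\int_{\cK_{M,L}}\E_z\,\varphi\Big(M\,\Xi_{L,T}(G_m^{\Phi_{i-1},O_i})\Big)\dd z .
\]
Let $\Phi_j$ be given by Proposition \ref{prop:replace} for $\Phi_{j-1}$, $\cZ_j$ and $\eps=1/L_j$. By Proposition \ref{prop:super},
\[
\cZ_{j+1}(\Phi_j,j)\le\cZ_j(\Phi_j,j)+j^3\sum_{L\ge L_j}e^{-L^3}\le\cZ_j(\Phi_{j-1},j-1)+2^{-j}.
\]
Since $\cZ_1=0$, we get $\cZ_i(\Phi_j,j)\le1$ for all $i\le j$.

The $\Phi_j$ converge to a sparse interaction $\Phi$. For fixed $L$ and bounded energy, the probability that the process $(\Phi_j,j)$ jumps before a given time tends to $0$. By Proposition \ref{prop:flow} the bound $\cZ_i\le1$ passes to the deterministic flow of $\Phi$. Thus, for $L_j\le L<L_{j+1}$ and $m,M,T\le j$, this flow satisfies
\begin{equation}\label{eq:detsuper}
\int_{\cK_{M,L}}\mathbf 1\Big[\big|\Xi_{L,T}(G_m^{\Phi_{j-1},O_j})\big|\ge2/M\Big]\dd z\le e^{-ML^3}.
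\end{equation}

\subsubsection*{Identification of the local limits}
Assume \eqref{eq:apriori}, and define $j=j(L)$ by $L_j\le L<L_{j+1}$. The relative entropy of $f_L$ with respect to $\mathcal Q_1$ is $O(L^3)$, and $\mathcal Q_1$ has density at most $1$. By the entropy inequality, the event in \eqref{eq:detsuper} has probability at most $C/M$. So does the complement of $\cK_{M,L}$. Hence
\[
\E_L\,\Xi_{L,T}(G_m^{\Phi_{j-1},O_j})\to0\qquad\text{for all }m,T .
\]
Along a further subsequence the balls $O_{j(L)}$ shrink to a point $O$. The potentials converge uniformly. So $G_m^{\Phi_{j-1},O_j}-G_m^{\Phi,O}\to0$ uniformly, outside the event that some pair in a fixed cube has relative position in $\pm2O_j$. This event has vanishing probability.

Therefore the regular state $T^{-1}\int_0^T\!\int_\T\mu_{t,y}\,\dd y\,\dd t$ is $(\Phi,O)$-balanced. Its ergodic decomposition is the average of those of the $\mu_{t,y}$. Proposition \ref{prop:gibbs} now gives Theorem \ref{thm:loceq}. \qed

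\subsection{Proof of Proposition \ref{prop:gibbs}}\label{sec:gibbs}
The ergodic component of a configuration is determined by spatial averages. It is thus a function of the untagged particles, and almost every component is balanced. So we may assume that $\mu$ is ergodic, regular and balanced, and has a positive density of probes.

\subsubsection*{Step 1: momenta}
Let $G$ be a bounded local function of the probe variables and of $\om$, smooth and compactly supported in the allowed values of $(P,\kappa)$. Let $a\in C_c^\infty(\R^3)$. Let $\Delta$ be a large cube from which the region where $G$ depends on $\om$ has been removed. Apply $\sC_1(\mathcal X\,\cdot)=0$ to $G\,a(p)\mathbf 1_\Delta(q)/|\Delta|$. As $\Delta\uparrow\R^3$, the ergodic theorem gives
\[
\sC_0(G)\langle\nabla a\rangle-\sC_0(\partial_\kappa G)\langle va\rangle-\sC_0(\cP_0G)\langle a\rangle=0 .
\]
Here $\langle\cdot\rangle$ is the integral against the momentum intensity of $\mu$, which is absolutely continuous. Take first $a$ with $\langle a\rangle=0\ne\langle va\rangle$, and then $a$ with $\langle a\rangle=1$. We find constants $\beta\in\R$ and $\ell\in\R^3$ such that, for all $G$,
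\[
\sC_0(\partial_\kappa G)=\beta\,\sC_0(G),\qquad\sC_0(\cP_0G)=-\ell\,\sC_0(G).
\]
The third particle can be regarded as a member of the environment of the probe. So the same identities hold for $\sC_1$. Together with the equation for $\mathcal X$ they give, on the allowed set,
\[
\sC_1=e^{-\beta E+\ell\cdot(P+p)}\,\dd P\,\dd E\,\dd p\ \sC_1^*(\dd Q,\dd x,\dd q,\dd\om).
\]
The density of $\mu$ is finite, so $e^{\ell\cdot p-\beta\phi(p)}$ is integrable. Hence $\beta>0$ and $\ell=\beta u$ with $|u|<\sup|\nabla\phi|$.

\subsubsection*{Step 2: positions}
Up to a constant, $\sC_1^*$ is the marginal of $e^{\beta\mathcal U}\sC_1$ on $(Q,x,q,\om)$. Define $\sC_0^*$ from $\sC_0$ in the same way. The equation for $\mathcal Y$, used for $|p|<R$, says that $(\nabla_q-\frac12\nabla_Q)\sC_1^*=0$.

Test this equation with $\varphi(Q,x)F(\om)\,a(q-y)F'(\om-y)$. Here $\varphi$ and $a\ge0$ are smooth, with small supports. The bounded functions $F$ and $F'\ge0$ vanish unless these supports are allowed. Each is a local function times a factor $(n-\sum w(q_l))_+$, so that $\mathcal U$ is bounded. As $|y|\to\infty$, $\mathcal U$ splits into the energy of the probe and that of the third particle. Averaging over $y$ and using the ergodic theorem, we get
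\[
\sC_0^*(\varphi F)\,[\nabla a]=\tfrac12\sC_0^*(\nabla_Q\varphi\,F)\,[a],\qquad [a]:=\mu\Big(\sum_{z}e^{\beta U(z|\om\setminus z)}a(q)F'(\om\setminus z)\Big).
\]
We can choose $a$ and $F'$ with $[a]>0$. Then $\nabla_Q\sC_0^*=2\mathbf c\,\sC_0^*$ for a constant vector $\mathbf c$. Now $\mathcal U$ is the energy of the probe in the field of all other particles, plus a term independent of $Q$. So the same equation holds for $\sC_1^*$, and therefore $\nabla_q\sC_1^*=\mathbf c\,\sC_1^*$.

The allowed values of $q$ form the exterior of a ball around $Q$, minus a discrete set. This set is connected. Hence, given the probe variables and the untagged particles, the third particle has there a density proportional to
\[
\Pi(z|\om)=\exp\{\mathbf c\cdot q+\beta u\cdot p-\beta\phi(p)-\beta U(z|\om)\},
\]
where $\om$ now includes the probe.

\subsubsection*{Step 3: the Gibbs equation}
We claim that for $B\ge0$
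\begin{equation}\label{eq:exchange}
\mu\Big(\sum_z\int B(z,z',\om\setminus z)\Pi(z'|\om\setminus z)\dd z'\Big)=\mu\Big(\sum_z\int B(z',z,\om\setminus z)\Pi(z'|\om\setminus z)\dd z'\Big).
\end{equation}
It suffices to consider $B$ that is local and compactly supported in $z$ and $z'$. Almost surely there are probes outside any large ball. Tag the nearest one, and the claim follows from Step 2.

Take $B=F(z,\om)\mathbf 1_\Delta(q')/|\Delta|$, with $F\ge0$ bounded, local and compactly supported in $z$, and let $\Delta\uparrow\R^3$. Recall that $U(z|\om)\ge-C$. The right side of \eqref{eq:exchange} tends to $\rho(\mu)\,\mu(\int F\,\Pi\,\dd z)<\infty$. If $\mathbf c\ne0$, the left side diverges for suitable $F$, by the ergodic theorem and Fatou's lemma. So $\mathbf c=0$. The left side then tends to a positive constant, independent of $F$, times $\mu(\sum_zF(z,\om\setminus z))$. This is \eqref{eq:gnz}. \qed

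\section{Proof of Proposition \ref{prop:super}}\label{sec:super}

Write $O=O_j$, $S=S_j$ and $A=A_\Phi$. Suppose that the statement fails. Then there are $L\to\infty$ and $\Phi'=\Phi'_L$ with $d(\Phi,\Phi')\to0$ such that, for one choice of sign, the event
\[
\big\{z_0\in\cK_{M,L},\ \pm\Xi_{L,T}(G_m^{\Phi,O})>1/M\big\}
\]
has measure at least $\frac12e^{-2ML^3}$ for $\dd z\otimes\mathbb P_z$. Let $\mathbb Q_L$ be the law of the path conditioned on this event. Let $\mu_L$ be the law of the configuration under $\mathbb Q_L$, averaged over time and translations.

At each time, the configuration has density at most $2e^{2ML^3}$ and satisfies $N+H\le CL^3$. As in Lemma \ref{lem:limit}, a subsequence of $\mu_L$ converges to a regular state $\mu$, and $\mu(G_m^{\Phi,O})\ne0$. We obtain a contradiction by showing that $\mu$ is $(\Phi,O)$-balanced.

\subsection{Forward and backward martingales}
We use the decomposition of \cite{LZ}. Let $F$ be a smooth bounded function of the configuration, which depends on the momenta only in a fixed bounded region. Let $\mathsf F$ be the integral of its translates over $\T_L$. Then $|\mathsf F|\le CL^3$, and a jump changes $\mathsf F$ by at most $C$.

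Start the process from $\dd z$ restricted to the invariant set $\{N+H\le CL^3\}$, whose mass is at most $e^{C'L^3}$. The two variables
\[
\mathsf M_\pm=\pm\big(\mathsf F(z_{TL})-\mathsf F(z_0)\big)-\int_0^{TL}(\pm A_{\Phi'}+S)\mathsf F(z_t)\,\dd t
\]
are compensated sums of jumps, for the process and for its time reversal respectively. The rate of nontrivial jumps is at most $CL^3$. So for $|a|\le1$ the integral of $e^{a\mathsf M_\pm}$ is at most $\exp(CL^3+Ca^2L^4)$. Jensen's inequality with $a=\pm L^{-1/2}$ gives $|\mathbb Q_L(\mathsf M_\pm)|\le CL^{7/2}$. Dividing by $TL^4$, we obtain
\begin{equation}\label{eq:basic}
\mu_L(SF)\to0,\qquad\mu_L(A_{\Phi'}F)\to0 .
\end{equation}
The bounds involve only $\|F\|_\infty$ and the size of the region, so $F$ may depend on $L$.

\subsection{Consequence of the noise}
For local $F$, the function $SF$ is bounded in $L^2(\mu_L)$, so $\mu(SF)=0$. Condition on the positions in a large cube. Consider the particles in a smaller cube together with their bonded partners. Their momenta have a density $f$ which is stationary for the symmetric jump generator $S$. Testing with $\arctan f$ on sets of bounded energy shows that $f$ is a.e.\ unchanged by the jumps. Lemma \ref{lem:bump}(i), the positivity of $\sum_{l>j}\gamma_l$ on $Y$, and martingale convergence give the following property.

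\smallskip
\noindent\textbf{(I)} \emph{Under $\mu$, the relative momentum of a bonded pair, given $P$, $K$ and all the other variables, has the microcanonical law on the level surface of $K$.}
\smallskip

In particular, the direction of $\xi$ for a probe is uniform and independent of all the other variables.

\subsection{Consequence of the Hamiltonian dynamics}
A \emph{test function} $G(\zeta,\om)$ is a smooth compactly supported function of $\zeta$, of $\sum_{l\in\om}w(q_l)$, and of finitely many sums of the two forms
\[
\sum_{l\in\om}\psi(\zeta,q_l),\qquad\sum_{l\in\om}\psi'(q_l,\tilde k_l).
\]
Here $\zeta$ is written with $\kappa$, the function $\psi$ is smooth with all derivatives $O(w(q_l))$, and $\psi'\in C_c^\infty$. We require that $G$ vanish unless $\zeta$ is allowed with a fixed positive margin. Let $F$ be the sum, over the choices of tagged particles, of $\kappa^{-1/2}G$ or of $\kappa^{-3/2}\xi_bG$. We claim that
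\begin{equation}\label{eq:stat}
\mu(AF)=0 .
\end{equation}

Let $F_L$ be obtained from $F$ by replacing $\phi(p_l)$ in $k_l$ with
\[
\phi(p_l)+\frac12\sum_mb_{lm}(W'-W)(x_{lm}).
\]
The force $b_{lm}\nabla(W'-W)$ acts only on hidden pairs, and never on the tagged particles. For a hidden pair, $\tilde k_l=\tilde k_m$ is half the total momentum and half the modified kinetic energy of the pair, and this force changes neither. So $A_{\Phi'}F_L$ does not contain $\nabla(W'-W)$.

It is bounded by $C(1+\sum w(q_l)|v_l|)$, and $\sum w(q_l)$ is bounded on its support. Hence it is bounded in $L^2(\mu_L)$. Since $d(\Phi,\Phi')\to0$, we have $A_{\Phi'}F_L-AF\to0$ in $\mu_L$-probability. Thus \eqref{eq:basic} gives \eqref{eq:stat}.

For a probe, $\dot x=2\xi$ and $\dot\xi=-\nabla_x\mathcal U$. So, on test functions,
\[
A=A^0+2\xi\cdot D,\qquad D=\nabla_x-\nabla_x\mathcal U\,\partial_\kappa ,
\]
where $A^0$ moves $Q$, $P$ and all the other particles, with $x$ and $\kappa$ frozen. We average \eqref{eq:stat} over the direction of $\xi$, using (I). The terms odd in $\xi$ disappear, and $\nabla_\xi(\xi_b|\xi|^{-3})$ has mean zero on spheres. The two choices of $F$ give
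\begin{equation}\label{eq:two}
\sC_0(A^0G)=0,\qquad\sC_1(A^0G)=0,\qquad\sC_0(DG)=0 .
\end{equation}
The last identity says that $D$ annihilates the conditional measures of $\sC_0$ given $\om^O$. When only the probe is tagged, hidden pairs are almost surely bonded. By (I), the law of their relative momenta given $(\zeta,\om^O)$ does not involve $\zeta$. Hence $D$ annihilates the conditional measures of $\sC_0$ given the whole of $\om$.

\subsection{Exchange of momentum with a distant particle}
Here only the probe is tagged. Fix an allowed $x_0$, and replace $\kappa$ by the coordinate
\[
\kappa_0=\kappa+\mathcal U(x)-\mathcal U(x_0).
\]
In these coordinates $D=\nabla_x$. Let $G$ be a test function evaluated at $(Q,P,x_0,\kappa_0,\om)$. There is a small ball $X$ around $x_0$ such that $\varphi(x)G$ is a test function for every $\varphi\in C_c^\infty(X)$. On $X\times\operatorname{supp}G$ we have $\sC_0=\dd x\otimes\sC'$, for a measure $\sC'$ on the remaining variables.

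Put $\tilde V=V-V_0$ and $\psi_x(y)=\tilde V(y-x/2)+\tilde V(y+x/2)$. For a function $\psi$ on $\R^3$ define
\[
\mathcal B[\psi]=-\sum_{l\in\om}\nabla\psi(q_l-Q)\cdot(\cP_l-\cP_0),\qquad\cP_l=\nabla_{p_l}-v_l\,\partial_\kappa .
\]
In the new coordinates, $A^0=A^0|_{x=x_0}+\mathcal B[\psi_x-\psi_{x_0}]$. Indeed the terms with $\nabla_{p_l}$ and $\nabla_P$ are the changes in the forces, and the terms with $\partial_\kappa$ give the time derivative of $\kappa_0$. Let $\mathcal T(\psi)=\sC'(\mathcal B[\psi]G)$. The first identity in \eqref{eq:two} shows that
\[
x\mapsto\mathcal T(\psi_x)\quad\text{is constant on }X .
\]

Since $\mu$ is translation invariant with finite energy, $\mathcal T$ is the divergence of a vector measure whose mass in unit cubes is uniformly bounded. Let $\mathcal T_e$ be its even part. Then $\mathcal T(\psi_x)=2(\mathcal T_e*\tilde V)(x/2)$. This is a real analytic function of $x\in\R^3$, because $\tilde V$ is the convolution of the Gaussian with a finite measure. It is therefore constant on all of $\R^3$.

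The Fourier transform of $\tilde V$ is $\delta\hat J(1+\hat\tau)$, which is smooth and has no zeros. It follows that $\mathcal T_e$ is a constant. Testing with $\psi(\cdot/r)$ gives $O(r^2)$ as $r\to\infty$, so this constant is zero. We have proved that
\[
\sC_0\big(\varphi(x)\,\mathcal B[\psi]G\big)=0\qquad\text{for every even }\psi\in C_c^\infty(\R^3).
\]

The field $\mathcal B[\psi]$ does not move positions, so we may condition on them, using a countable family of functions $\psi$. Let $l$ be a particle such that $x_{lm}\notin\pm2O$ for all $m$. Then $\tilde k_l=k_l$, and no other $\tilde k_m$ depends on $p_l$. Almost surely $q_m-Q\ne\pm(q_l-Q)$ for all $m\ne l$. So we can choose $\psi$ with $\nabla\psi$ equal to a given basis vector at $q_l-Q$, and to zero at all the other points $q_m-Q$.

Hence $\cP_l-\cP_0$ annihilates the conditional measure of $(P,\kappa,p_l)$ given the other variables of $(\zeta,\om^O)$. By (I) we may also condition on the momenta of the hidden pairs. Tagging $l$, we conclude that \emph{$\mathcal X$ annihilates the conditional measures of $\sC_1$ given $\om$}.

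\subsection{The commutator and the end of the proof}
Let $G=\varphi(\zeta)F(\om^O)$ be a test function with three tagged particles. Then $\mathcal XG$ is a test function, so $\sC_1(A^0\mathcal XG)=0$ by \eqref{eq:two}. For fixed $\om$, the function $A^0G$ is smooth and compactly supported in $\cO(\om)$, and $\mathcal XA^0G$ is $\sC_1$-integrable. So $\sC_1(\mathcal XA^0G)=0$ as well, and $\sC_1([\mathcal X,A^0]G)=0$.

We compute the commutator in the coordinates $(Q,P,x,E,q,p)$, which are smooth because $\Phi$ is smooth. We have $A^0E=\sum_{l\in\om}v_l\cdot\nabla_{q_l}\mathcal U$. Thus the only coefficients of $A^0$ that depend on $p$ or $P$ are those of $\nabla\phi(p)\cdot\nabla_q+\frac12P\cdot\nabla_Q$, and
\[
[\mathcal X,A^0]=D^2\phi(p)\nabla_q-\tfrac12\nabla_Q=\mathcal Y .
\]
Therefore $\mathcal Y$ annihilates the conditional measures of $\sC_1$ given $\om^O$. The state $\mu$ is balanced, which contradicts $\mu(G_m^{\Phi,O})\ne0$. \qed

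\appendix

\section{Proof of Proposition \ref{prop:flow}}\label{app:flow}

Fix $T$ and a compact set $\cK\subset\Omega_L$. For all smooth interactions, the trajectories starting in $\cK$ stay in one compact set. If $x_{ik}$ meets a ball of radius $r\le1$ during $[-T,T]$, then it spends a time at least $cr$ in the doubled ball. By Liouville's theorem, the initial data for which this happens have measure at most $Cr^2$.

Consequently, for any smooth interaction, the trajectory avoids the supports of all $W_l$, $l>j$, outside a set of measure $C2^{-j}$. Apply this to $X^j$. Outside that set, $X^l=X^j$ on $[-T,T]$ for all $l\ge j$. This defines $X_t$, which inherits the conservation of $\dd z$ and $H$.

Let $z^n(t)$ be the trajectory for $\Phi^n$. Outside a set of measure $C2^{-j}$, the vector field of $\Phi^n$ along $z^n$ differs from that of $(V,W_1+\dots+W_j)$ by at most
\[
C\,d(\Phi^n,\Phi)+C\sum_{i\ne k}\big(|W^n-W|+|\nabla W^n-\nabla W|\big)(x^n_{ik}(t)).
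\]
By Liouville's theorem this tends to $0$ in $L^1(\cK\times[-T,T])$. Apply Gronwall's lemma with the Lipschitz constant of the $j$-th vector field. Then let $n\to\infty$, and finally $j\to\infty$. \qed

\section{Equilibrium properties}\label{app:thermo}

\subsection{Proof of Lemma \ref{lem:pressure}}
We use the following form of the cluster expansion \cite[Theorem 1 and its proof]{Ue}. Let $\mathsf m$ be a complex measure on a space of polymers, with pair weights $1+\mathsf z$ such that $|1+\mathsf z|\le1$. Suppose that for some function $a\ge0$
\[
\int e^a\,\dd|\mathsf m|<\infty,\qquad\int|\mathsf z(\mathsf A,\mathsf A')|\,e^{a(\mathsf A')}\,|\mathsf m|(\dd\mathsf A')\le a(\mathsf A).
\]
Then the logarithm of the partition function is an absolutely convergent series over clusters. The clusters rooted at $\mathsf A$ contribute at most $e^{a(\mathsf A)}$. The sum over all clusters $(\mathsf A_i)$, weighted by $\sum_i|\mathsf z(\mathsf A,\mathsf A_i)|$, is at most $a(\mathsf A)$.

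Take as polymers the finite configurations that are connected at distance $R_1+1$, with $\dd\mathsf m=\exp\{\sum_i\la\cdot\su_i\}\dd z$. All bond terms are internal to polymers. The weight $1+\mathsf z$ is the Boltzmann factor of the $V$-interaction of two polymers, times the indicator that their distance exceeds $R_1+1$. Let $a(\mathsf A)$ be the number of particles of $\mathsf A$, and put
\[
\mathfrak z(\la)=\int e^{\alpha+\beta u\cdot p-\beta\phi(p)}\dd p.
\]
The potentials are nonnegative, and connected configurations of $n$ points meeting a unit cube have $\dd q$-volume at most $C^nn!$. So the condition holds, with room to spare, if $(1+\beta)\mathfrak z$ is small. It holds also for nearby complex $\la$, and for continuous profiles when $L$ is large.

The limit can then be taken term by term. This gives analyticity and the limit of $L^{-3}\log Z_L$. It also shows that, on this region, $|\Delta|^{-1}\log Z_\Delta\to\Psi$ along the dilates of any parallelepiped. Finally $\Psi=\mathfrak z+O(e^{2\alpha})$, with derivatives, locally uniformly in $(\beta,u)$. Since $1$, $p$ and $\phi(p)$ are linearly independent, $D^2\mathfrak z\ge ce^\alpha$. This gives $D^2\Psi>0$ for $\alpha<\alpha_0(\beta,u)$. \qed

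\subsection{Proof of Lemma \ref{lem:static}}
By \eqref{eq:superstable}, the interaction across the boundary of a large cube $\Delta$ has mean $o(|\Delta|)$ under any state. Gibbs' inequality in $\Delta$ then reads
\begin{equation}\label{eq:gibbsineq}
\mathcal S_\Delta(\nu)+|\Delta|\,\la\cdot\bu(\nu)\le\log Z_\Delta(\la)+o(|\Delta|).
\end{equation}
So $h(\nu|\la)\ge0$ for every $\la$.

(i) Use $h(\nu|\la+\eta)\ge0$ for small $\eta$. This gives $h(\nu|\la)\ge\eta\cdot(\bu(\nu)-\nabla\Psi(\la))-C|\eta|^2$, and it remains to optimize in $\eta$.

(ii) Let $\mathbb B$ be the set of two-particle polymers that satisfy the first three conditions in \eqref{eq:probe} and lie at distance more than $R_1+1$ from $\partial\Delta$. Then $\mathsf m(\mathbb B)\ge c|\Delta|$. Multiply the weights of these polymers by $t\in[0,1]$, and call the partition function $Z^t$. If $\nu$ has no probes, then \eqref{eq:gibbsineq} holds with $Z^0$.

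The derivative of $\log Z^t$ is the integral over $\mathsf A\in\mathbb B$ of the mean of $\prod_i(1+\mathsf z(\mathsf A,\mathsf A_i))$. By the last bound quoted from \cite{Ue}, this mean is at least $e^{-2}$. So $\log Z^0\le\log Z^1-c|\Delta|$, which proves (ii).

(iii) We first show that $h(\nu|\tilde\la)=0$. The entropy $\mathcal S_\Delta(\nu)$ is at least the conditional entropy given the outside of $\Delta$. By the DLR equations the latter equals
\[
\nu\big(\log Z_\Delta(\tilde\la|\om)\big)-|\Delta|\,\tilde\la\cdot\bu(\nu)+o(|\Delta|),
\]
where $Z_\Delta(\tilde\la|\om)$ is the partition function with boundary condition $\om$. The Gibbs measure in $\Delta$ with empty boundary condition has bounded density, because $U(z|\om)\ge-C$. So Jensen's inequality gives $\nu(\log Z_\Delta(\tilde\la|\om))\ge\log Z_\Delta(\tilde\la)-o(|\Delta|)$. Hence $h(\nu|\tilde\la)=0$, and $\tilde\la$ minimizes the convex function $h(\nu|\cdot)$.

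If $h(\nu|\la)$ is small, then by (i) we have $\bu(\nu)=\nabla\Psi(\la')$ for some $\la'\in\cD$ with $|\la'-\la|^2\le Ch(\nu|\la)$. The point $\la'$ is a nondegenerate critical point of $h(\nu|\cdot)$. Thus $\tilde\la=\la'$.

It remains to compute the currents. From now on $\beta$, $u$, $\rho$ and $\Psi$ refer to $\tilde\la$. By \eqref{eq:gnz}, the correlation functions of $\nu$ are bounded by those of a Poisson process. So the terms containing $\nabla W\in L^1$ are integrable. Integrating by parts in \eqref{eq:gnz} and using translation invariance, we find that time derivatives of local observables have mean zero.

Let $\sj_i^0$ be the current \eqref{eq:current} with $q$ in place of $\tilde q$. After exchanging $i$ and $k$ in one term, the mean of $\sj_i-\sj_i^0$ is that of $\frac{\dd}{\dd t}[\su_i\otimes(\tilde q_i-q_i)]$, which is zero.

Under $\nu$ the momenta are independent of each other and of the positions. Their means satisfy $\langle v\rangle=u$, $\langle p\otimes(v-u)\rangle=I/\beta$ and $\langle\phi\,(v-u)\rangle=u/\beta$. Let $\Sigma$ be the mean density of $\sum_k\nabla_{q_k}U_i\otimes x_{ik}$. Then
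\[
\bj(\nu)=\bu(\nu)\otimes u+\big(0,\ \rho I/\beta+\Sigma,\ u\cdot(\rho I/\beta+\Sigma)\big).
\]
To find $\Sigma$, apply a linear map $B$ to all positions, and use \eqref{eq:gibbsineq} for the image of $\nu$ in $B\Delta$. Let $e_B$ be the new energy per unit of the original volume. We get
\[
\Psi+\rho\log\det B-\beta(e_B-e)\le\Psi\det B,
\]
with equality at $B=I$. The derivative of $e_B$ at $B=I$ is $-\Sigma$. Hence $\rho I+\beta\Sigma=\Psi I$. Therefore $\bj(\nu)=\bu(\nu)\otimes u+\mathsf P\,(0,I,u)$, which is the identity $\bj_b(\nu)=\nabla\Psi_b(\tilde\la)$. \qed

\end{document}
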